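\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{lem}[theo]{Lemma}
\def\bbC{{\mathbb C}}
\def\bbZ{{\mathbb Z}}
\def\cO{{\mathcal O}}
\def\cL{{\mathcal L}}
\def\cK{{\mathcal K}}
\def\cN{{\mathcal N}}
\def\Pg{\overline{\mathcal P}_g}
\def\G{\Gamma}
\def\s{\sigma}
\def\p{\partial}
\def\f{\varphi}
\def\Sing{\operatorname{Sing}}
\def\dv{\operatorname{div}}

\title{Symmetric divisors on theta divisors and a characterization of Prym varieties by one quadrisecant}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that one quadrisecant plane of the Kummer variety characterizes Prym varieties among all simple principally polarized abelian varieties, provided the sums and differences of the points of secancy are not all of order two. Nothing is assumed about the singularities of the theta divisor. The main new step is to show that on a simple non-Jacobian of dimension at least six, every symmetric Weil divisor on the theta divisor is Cartier.
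\end{abstract}

\section{Introduction}

Let $\s$ be an involution without fixed points of a smooth curve $\G$. The image of $1-\s$ in the Jacobian $J(\G)$ is in a natural way a principally polarized abelian variety (ppav), called the Prym variety. The Prym--Schottky problem is to describe the closure $\Pg$ of the locus of these in the moduli space $\mathcal A_g$. This closure contains the Jacobians. It also contains the Prym varieties of nodal curves with an involution that fixes exactly the nodes and preserves their branches. For $g\le5$ it is all of $\mathcal A_g$ (see \cite{be}), so we assume $g\ge6$ throughout.

Let $X=\bbC^g/\Lambda$ be a ppav with Riemann theta function $\theta$ and theta divisor $\Theta$. The vector $K(z)\in\bbC^{2^g}$ of theta functions of the second order defines the Kummer map, and satisfies
\begin{equation}\label{add}
\theta(z+a)\,\theta(z-a)=K(z)\cdot K(a).
\end{equation}
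Krichever \cite{kr} proved Welters' conjecture that one trisecant line of the Kummer variety characterizes Jacobians. For Prym varieties, Fay \cite{fay} and Beauville and Debarre \cite{bd} found quadrisecant planes: the vectors $K(a_1),\dots,K(a_4)$ are linearly dependent whenever the four points
\begin{equation}\label{u}
\begin{aligned}
u_1&=\tfrac12(a_1+a_2+a_3+a_4),& u_2&=\tfrac12(a_1+a_2-a_3-a_4),\\
u_3&=\tfrac12(a_1-a_2+a_3-a_4),& u_4&=\tfrac12(a_1-a_2-a_3+a_4)
\end{aligned}
\end{equation}
lie on a symmetric translate of the Abel--Prym curve.

The direct analog of the trisecant theorem is false \cite{bd}. Indeed, an elliptic curve of degree $2$ in $X$ is mapped by $K$ to a plane, and for $g\ge7$ the ppavs containing such a curve have more moduli than the Pryms. The known converses therefore ask for more than one plane. Debarre \cite{deb} uses a one-dimensional family of quadrisecants. Grushevsky and Krichever \cite{gk} use a symmetric pair, in which the second plane is obtained from the first by changing the sign of one $u_i$. In this paper we show that for simple $X$ the second plane is not needed.

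The paper is organized as follows. In section 2 we show that a symmetric divisor on $\Theta$ imposes a differential equation on $\theta$, and use it to prove that the divisor is Cartier. In section 3 we apply this to a matrix of cubic expressions in translates of $\theta$, and deduce the second quadrisecant from the first. In section 4 we produce a curve in $X$, and in section 5 we identify $X$ with its Prym variety. The theorem of \cite{gk} is not used.

\begin{theo}[Main theorem]\label{main}
A simple ppav $X$ of dimension $g\ge6$ lies in $\Pg$ if and only if there are vectors $a_1,\dots,a_4\in\bbC^g$ and constants $\alpha_1,\dots,\alpha_4$, not all zero, such that the points $a_i\pm a_j$ $(i<j)$ are non-zero in $X$, are not all of order two, and
\begin{equation}\label{quad}
\alpha_1K(a_1)+\alpha_2K(a_2)+\alpha_3K(a_3)+\alpha_4K(a_4)=0.
\end{equation}
If $X$ is not a Jacobian, every such quadrisecant is one of those described above. That is, $X$ is the Prym variety of a smooth or nodal curve for which, possibly after changing the sign of $a_4$, the points (\ref{u}) lie on a symmetric translate of the Abel--Prym curve.
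\end{theo}

\begin{cor}
If $X$ is simple and not in $\Pg$, then its Kummer variety has only finitely many coplanar quadruples of distinct points. Each is the image of four points of $X[4]$ that are congruent modulo $X[2]$.
\end{cor}
\begin{proof}
By the theorem all $a_i\pm a_j$ are of order two, and hence $4a_i=0$.
\end{proof}

The proof also covers many non-simple ppavs. The exponent of an abelian subvariety is the least $e>0$ such that $e$ times the orthogonal projector onto its tangent space is an endomorphism of $X$. We call a non-zero proper abelian subvariety {\it small} if it has dimension at most $5$ or exponent at most $3$.

\begin{theo}\label{nonsimple}
The main theorem also holds for every ppav of dimension $g\ge6$ that has no small subvarieties and has a locally factorial theta divisor.
\end{theo}

For simple $X$, factoriality is replaced by the following result.

\begin{theo}\label{cartier}
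Let $X$ be a simple ppav of dimension $g\ge6$ that is not a Jacobian. Then every Weil divisor on $\Theta$ that is invariant under $z\mapsto-z$ is Cartier.
\end{theo}

The ``only if'' part of Theorems \ref{main} and \ref{nonsimple} follows from \cite{fay,bd}. If $X$ is a limit of Pryms, their symmetric Abel--Prym curves have fixed degree, and so specialize to a curve in $X$. Linear dependence is a closed condition, so four general points $u_i$ on a component of this curve give the required $a_i$. The rest of the paper proves the other assertions.

One would like to remove the condition on points of order two as well. We have not been able to decide whether a quadrisecant with all $a_i\pm a_j$ of order two forces a simple ppav to lie in $\Pg$.

\section{Symmetric divisors on the theta divisor}

{\bf Notations.} We write $T=\bbC^g$ for the tangent space of $X$ and put $L=\cO(\Theta)$. The function $\theta_u(z)=\theta(z+u)$ is a section of $L_u=L\otimes P_u$, where $P_u\in{\rm Pic}^0(X)$, and its divisor is $\Theta_u$. The words even, odd and symmetric refer to $z\mapsto-z$.

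For indecomposable $X$ we use the following standard facts. The divisor $\Theta$ is irreducible and normal \cite{el}, and ${\rm Pic}(X)={\rm Pic}(\Theta)$ \cite[XII]{sga}. The space $H^0(\Theta,L_u)$ is spanned by $\theta_u$ if $u\ne0$ in $X$, while $H^0(\Theta,L)\cong T$ consists of the derivatives $\p_V\theta$. All sections of $L^2$ on $X$ are even. This last fact drives the present section, as it does, in a different way, the papers \cite{hj,mep}.

In this section $X$ is as in Theorem \ref{cartier}, $G$ is a symmetric Weil divisor on $\Theta$, and $U=X\setminus\Theta$.

\medskip
\noindent{\bf A differential equation for the theta function.}
Let $\|\theta\|^2$ be the usual $\Lambda$-periodic norm of $\theta$. Choose linear coordinates $z_k$ in which the functions $q_k=\p_k\ln\|\theta\|^2$ satisfy $\bar\p q_k=-d\bar z_k$ on $U$. We declare the $dz_k$ orthonormal. The form $\omega_k=dq_k+d\bar z_k$ is meromorphic, and differs from $d(\p_k\ln\theta)$ by a constant form.

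The class of $G$ in $H^4(X)$ is represented by a real constant form
$$c=\sum_{k<l}c_{kl}\wedge d\bar z_k\wedge d\bar z_l,\qquad c_{kl}\in\Lambda^2T^*.$$
As $c$ is real, the operator $\Phi:dz_k\wedge dz_l\mapsto c_{kl}$ on $\Lambda^2T^*$ is Hermitian. We put
$$\Omega=\sum_{k<l}c_{kl}\wedge\omega_k\wedge\omega_l,\qquad
\psi=\sum_{k<l}c_{kl}\wedge\Big(q_kd\bar z_l-q_ld\bar z_k+\tfrac12(q_kdq_l-q_ldq_k)\Big).$$
Both forms are even, and $\Omega=c+d\psi$ on $U$.

\begin{lem}\label{pde}
The form $\Omega$ vanishes identically, and the pair $(c,-\psi)$ represents the class of $G$ in $H^4(X,U;\bbC)$.
\end{lem}
\begin{proof}
Consider the complex $\Pi=[\Omega^2_X(\Theta)\to\Omega^3_X(2\Theta)\to\Omega^4_X(3\Theta)\to\cdots]$, starting in degree $2$. The Hodge filtration on $\cO(*\Theta)$ is contained in the pole order filtration (\cite{sa1}, \cite[\S\S7, 9]{mp}). Thus there is a complex $F$ with $\Omega_X^{\ge2}\subset F\subset\Pi$ and $\mathbb H^k(F)=F^2H^k(U,\bbC)$. The terms of $\Pi$ have no higher cohomology, so $\mathbb H^k(\Pi)$ is computed by global sections. Since the sections of $L^2$ are even, {\it all sections of $\Omega^3_X(2\Theta)$ are odd}.

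It follows that the even part of $H^3(U)$ has $F^2=0$, so its Hodge types $(p,q)$ satisfy $p,q\le1$. Its weights are at least $3$, so it is zero. Hence the even part of $H^4(X,U;\bbC)$ injects into $H^4(X,\bbC)$.

Locally $q_k=s_k/\theta$ with $s_k$ smooth, and $q_kdq_l-q_ldq_k=(s_kds_l-s_lds_k)/\theta^2$. Thus the $(3,0)$ part of $\psi$ has at most a double pole. Its $(2,1)$ part has at most a simple pole, because $\bar\p q_k$ is constant. So $\psi$ belongs to the Dolbeault resolution of $\Pi$, and $\Omega$ represents the image of $c$ in $\mathbb H^4(\Pi)$. This image is zero, since $c$ already vanishes in $\mathbb H^4(F)\subset H^4(U,\bbC)$. Therefore $\Omega$ is the differential of a section of $\Omega_X^3(2\Theta)$, and is odd. Being also even, it is zero.

Now $(c,-\psi)$ and $G$ define even classes in $H^4(X,U;\bbC)$ with the same image in $H^4(X,\bbC)$, so these classes are equal.
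\end{proof}

The coefficient of $\theta^{-3}$ in the equation $\Omega=0$ gives
\begin{equation}\label{lead}
\sum_{l,m}\p_l\p_m\theta\ \,\Phi(d\theta\wedge dz_l)\wedge d\theta\wedge dz_m=0\qquad\hbox{in $\Lambda^4T^*$, at all points of }\Theta.
\end{equation}

\medskip
\noindent{\bf The singularities in codimension four.}
We use two recent results of Huang and Jiang \cite{hj} and of Meng and Popa \cite{mep}. The first is that a ppav with $\dim\Sing\Theta=g-3$ is a hyperelliptic Jacobian. Thus in our case $\dim\Sing\Theta\le d:=g-4$.

The second concerns a non-empty proper subscheme $Z$ of an indecomposable ppav such that $H^i(I_Z\otimes L^2\otimes P_x)=0$ for all $i>0$ and all $x$. It says that $Z$ is an integral, geometrically nondegenerate GV-subscheme. By \cite{pp,sch} (see \cite[\S\S1, 2.3]{hj}) this has the following consequences for $Z$ and for the scheme $S=\{s: Z+s\subset\Theta\}$.
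\begin{itemize}
\item[(a)] $Z$ and $S$ are integral and Cohen--Macaulay, and $\dim Z+\dim S=g-1$.
\item[(b)] The $\theta_s$ with $s\in S$ generate $I_Z$, and $H^1(I_S\otimes L^2)=0$.
\item[(c)] If $m:X\times X\to X$ is the addition, the natural map $Rp_{2*}(p_1^*I_Z\otimes m^*L)\to p_{2*}m^*L=\cO_X$ is the derived dual of $\cO_X\to\cO_S$.
\end{itemize}
From now on $Z$ is the zero scheme of the first Hodge ideal $I_1(\Theta)$. It is symmetric, is supported in $\Sing\Theta$, and satisfies the required vanishing by \cite[Theorem 28.2]{mp}.

\begin{lem}\label{sing}
Let $\Sigma$ be a component of $\Sing\Theta$ of dimension $d$. Near a general point of $\Sigma$, the divisor $\Theta$ is the product of a polydisc and a threefold singularity. This singularity is a node if $\Sigma\ne Z$, and is of type $A_2$, $A_3$ or $D_4$ if $\Sigma=Z$.
\end{lem}
\begin{proof}
Cutting by $d$ general very ample divisors gives an isolated singularity $f$ in four variables. The ideal $I_1(\Theta)$ restricts to $I_1(f)$ \cite[\S16]{mp}. Since $Z$ is integral or empty, $I_1(f)$ is the unit ideal if $\Sigma\ne Z$ and the maximal ideal $\mathfrak m$ if $\Sigma=Z$.

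Let $\nu$ be the number of spectral numbers of $f$ that are less than $2$. Modulo $f$, the ideal $I_1(f)$ agrees with an ideal whose image in the Milnor algebra has codimension $\nu$ \cite{sa2,jksy}. As $f\in\mathfrak m^2$, we get $\nu=0$ and $\nu=1$ in the two cases.

The number $\nu$ does not increase under deformation \cite{st}, and it equals $0,1,2$ for $A_1,A_2,A_4$. Every singularity other than $A_1$ deforms to $A_2$, and every one other than $A_1,A_2,A_3,D_4$ deforms to $A_4$. This gives the list. These singularities have no moduli, which gives the product structure.
\end{proof}

\noindent{\bf The nodal components.}
Let $\Sigma\ne Z$ be a component of dimension $d$. Let $\Sigma^\circ$ be the open set where $\Sigma$ is smooth and the quadratic term $Q$ of $\theta$ has rank $4$. Let $N=N_z\subset T^*$ be the conormal space at $z\in\Sigma^\circ$, so that $Q\in{\rm Sym}^2N$. The two families of isotropic planes in $N$ span the summands of $\Lambda^2N=\Lambda^+\oplus\Lambda^-$, and $\Lambda^+\wedge\Lambda^-=0$.

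Let $\Phi_0$ be the restriction of $\Phi$ to $\Lambda^2N$, followed by the orthogonal projection to $\Lambda^2N$. Let $\Phi_0^t$ be its transpose with respect to the wedge product. We denote by $R=R_z$ the trace-free part of $\Phi_0+\Phi_0^t$.

\begin{lem}
The operator $R_z$ is Hermitian and depends holomorphically on $z\in\Sigma^\circ$.
\end{lem}
\begin{proof}
In the basis of $\Lambda^2N$ given by an orthonormal basis of $N$, the wedge product has a real orthogonal matrix. So $\Phi_0^t$ is Hermitian together with $\Phi_0$.

As a point of $\Theta$ approaches $z$, the direction of $d\theta$ can be made to tend to any isotropic $\xi\in N$. Write $Q=\xi\xi'+\eta\eta'$. In the limit, (\ref{lead}) becomes
\begin{equation}\label{pm}
\Phi e\wedge f+e\wedge\Phi f=0
\end{equation}
for $e=\xi\wedge\eta$ and $f=\xi\wedge\eta'$. Any two isotropic planes of opposite families are of this form. Hence (\ref{pm}) holds for all $e\in\Lambda^+$ and $f\in\Lambda^-$.

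Write $\Phi|_{\Lambda^2N}=\Phi_0+\Phi_1+\Phi_2$, with $\Phi_i$ taking values in $\Lambda^{2-i}N\otimes\Lambda^iN^\perp$. Equation (\ref{pm}) gives $f\otimes\Phi_2e+e\otimes\Phi_2f=0$, so $\Phi_2=0$. It also shows that each coordinate $b:\Lambda^2N\to N$ of $\Phi_1$ satisfies $b(e)\wedge f+b(f)\wedge e=0$.

Contractions with vectors of $N^*$ satisfy this last equation, and we claim that there are no other solutions. Take $e=\xi\wedge\eta$, $f=\xi\wedge\eta'$, and multiply the equation by $\eta$. We see that $b(e)\in\langle\xi,\eta,\eta'\rangle$, which is the polar hyperplane of $\xi$. This holds for every $\xi$ in the plane $e$, so $b(e)$ lies in that plane. Write $N=A\otimes B$ with $\Lambda^+={\rm Sym}^2A$. Then $b(a^2)=a\otimes\ell(a)$ for a linear map $\ell:A\to B$. Such maps form a four-dimensional space, so on $\Lambda^+$ they are all contractions. After subtracting a contraction we have $b|_{\Lambda^+}=0$. Then $b(f)\wedge\Lambda^+=0$ for $f\in\Lambda^-$, so $b=0$.

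Thus $\Phi_1$ is the derivation induced by a linear map $N\to N^\perp$. Consequently
$$\Phi e\wedge f+e\wedge\Phi f=Re\wedge f\qquad\hbox{for all $e,f\in\Lambda^2N$ with $e\wedge f=0$.}$$
This property determines the trace-free operator $R$ without reference to the metric, so $R$ is holomorphic in $z$.
\end{proof}

The next lemma is in the spirit of the theorems on the normal holonomy of complex submanifolds \cite{cdo}; we give a direct proof. It uses Ran's nondegeneracy lemma \cite[Lemma II.12]{ran}: on an $n$-dimensional subvariety of a simple abelian variety, any $k$-dimensional space of constant $1$-forms has rank $\min(k,n)$ at a general point.

\begin{lem}\label{hol}
We have $R=0$.
\end{lem}
\begin{proof}
For $z,w\in\Sigma^\circ$ let $\pi_{zw}:N_z\to N_w$ be the orthogonal projection. The identity $\langle R_ze,f\rangle=\langle e,R_wf\rangle$, for $e\in\Lambda^2N_z$ and $f\in\Lambda^2N_w$, is holomorphic in $z$ and antiholomorphic in $w$. It holds for $z=w$, and hence for all $z,w$. Thus $\Lambda^2\pi_{zw}$ intertwines $R_z$ and $R_w$.

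We claim that for general $w$ there is a $z$ for which $\pi_{zw}$ has rank $3$. The map $z\mapsto N_z$ is not constant, since $X$ is simple, and it extends to a resolution of $\Sigma$. There the equations $\det\pi_{zw}=0$, for fixed $w$, define non-empty divisors. They have no common point, as one sees by taking $w=z$. So for general $w$ such a divisor meets $\Sigma^\circ$. The kernel of $\pi_{zw}$ consists of the forms in the $d$-dimensional space $N_w^\perp$ that vanish on $T_z\Sigma$. By Ran's lemma applied to our divisor, this kernel has dimension at most one at its general point. This proves the claim.

So $R_w$ preserves $\Lambda^2$ of a hyperplane in $N_w$. It is Hermitian, and symmetric for the wedge product. Hence $N_w$ has an orthonormal basis $x_0,\dots,x_3$ such that $x_0\wedge x_i$ and $x_j\wedge x_k$ are eigenvectors with a common eigenvalue $\rho_i$, for $\{i,j,k\}=\{1,2,3\}$.

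Suppose $R\ne0$. Then some $\rho_i$ differs from the other two. The eigenvalues of $R$ are real and holomorphic, hence constant. The $\rho_i$-eigenspace contains exactly two decomposable lines. Near a general point they define holomorphic families of planes $N'_z,N''_z\subset N_z$ with $N'_z\perp N''_z$. By analytic continuation as above, $N'_z\perp N''_w$ for all nearby $z$ and $w$.

The spans $T',T''\subset T^*$ of the two families are therefore orthogonal. The forms in $T'$ have rank at most $\dim T'-2$ on $\Sigma$, so $\dim T'\ge d+2$ by Ran's lemma. The same holds for $T''$. Hence $g\ge2d+4=2g-4$, which is false.
\end{proof}

\begin{lem}\label{nodal}
The divisor $G$ is Cartier at a general point $z$ of $\Sigma$.
\end{lem}
\begin{proof}
Choose the coordinates centered at $z$, with $N=\langle dz_1,\dots,dz_4\rangle$. Let $B$ be a small ball in the slice $z_5=\dots=z_g=0$. The local class group of the node is $\bbZ$, and it injects into $H^4(B,B\setminus\Theta;\bbC)=H^3(B\setminus\Theta,\bbC)=\bbC$. A class in this group is determined by its period over $\varepsilon S^3$. Here $S^3$ is the real unit sphere for linear coordinates in which $Q$ is a sum of squares.

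By Lemma \ref{pde} the class of $G$ is, up to sign, that of $\psi+\beta$, where $\beta$ is smooth on $B$ and $d\beta=c$. On $\varepsilon S^3$ we have $q_k=p_k+O(1)$, where $p_k=\p_k\ln Q$ vanishes for $k>4$. Letting $\varepsilon\to0$, we find that the period is
$$\frac12\int_{S^3}\ \sum_{k<l\le4}\Phi_0(dz_k\wedge dz_l)\wedge(p_kdp_l-p_ldp_k).$$
As a linear function of $\Phi_0\in{\rm End}(\Lambda^+\oplus\Lambda^-)$, this is invariant under $SO(4)$ and changes sign under a reflection. It is therefore a multiple of the difference of the traces of the two diagonal blocks of $\Phi_0$. These traces are the same for $\Phi_0^t$, and $\Phi_0+\Phi_0^t$ is scalar by Lemma \ref{hol}. So the period is zero.
\end{proof}

\noindent{\bf The remaining component.}
For a subvariety $Y$ of codimension $n$ we put $\omega'_Y=\mathcal Ext^n(\cO_Y,\cO_X)=\omega_Y\otimes\Lambda^gT$.

\begin{lem}\label{last}
If $\dim Z=d$, then $G$ is Cartier at a general point of $Z$.
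\end{lem}
\begin{proof}
Start with the Chern class of $G$ in $H^1(\Theta_{\rm reg},\Omega^1)$. Apply the connecting maps of the conormal sequence and of $0\to\cO(-2\Theta)\to\cO(-\Theta)\to\cO_\Theta(-\Theta)\to0$. This gives an even class in $H^3(X\setminus\Sing\Theta,L^{-2})$, and so an even section $\delta$ of the local cohomology sheaf $\mathcal H^4_{\Sing\Theta}(L^{-2})$. It vanishes wherever $G$ is Cartier. The sheaf has no sections supported in codimension five, so by Lemma \ref{nodal} $\delta$ is supported on $Z$.

Suppose $G$ is not Cartier at a general point of $Z$, and compute $\delta$ on the threefold singularity $f=0$ of Lemma \ref{sing}. The $A_2$ singularity is factorial, so $f=x_1x_2+x_3^2+x_4^4$ or $f=x_1x_2+x_3^3+x_4^3$. Both have small resolutions, and the strict transform of $G$ has non-zero degree on some exceptional curve. So its class in $H^1(\Omega^1)$ is non-zero. It stays non-zero on the complement of the exceptional curves, which have codimension two. The two connecting maps are injective for reasons of depth. Hence $\delta\ne0$.

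The element $\delta$ is invariant under the weighted action of $\bbC^*$, which acts trivially on the class group. It is thus a combination of the elements $f^2\prod x_i^{-n_i}$ with $n_i\ge1$ and $\sum n_iw_i=2$. The weights $w_i$ are $(\frac12,\frac12,\frac12,\frac14)$ or $(\frac12,\frac12,\frac13,\frac13)$, and in both cases this forces $\sum(n_i-1)=1$. So $\delta$ is annihilated by $I_Z^2$ but not by $I_Z$. Multiplication by it is therefore a non-zero map
$$\delta:I_Z\otimes L^2\longrightarrow\omega'_Z$$
commuting with $z\mapsto-z$. We show that no such map exists.

The threefold $S$ is symmetric, so $\theta(z-s)$ vanishes on $Z\times S$. By (\ref{add}), multiplication by $\delta(\theta(z-s))$ maps $m^*L|_{Z\times S}$ to $\omega'_Z\boxtimes L^2|_S$. By (c) we have $R^dp_{2*}(m^*L|_{Z\times X})=\omega'_S$, compatibly with the involution. Taking the top direct image, we get an equivariant map
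$$\omega'_S\longrightarrow H^d(\omega'_Z)\otimes L^2|_S=H^g(\cO_X)\otimes L^2|_S .$$
For general $s\in S$ we have $\delta(\theta_{-s})\ne0$ by (b). By Serre duality on $Z$, the map is non-zero at such $s$.

A constant $3$-form that is non-zero on $S$ gives a section of $\omega'_S$ on which the involution acts by $(-1)^{g+3}$. On $H^g(\cO_X)$ the involution acts by $(-1)^g$. We thus obtain a non-zero odd section of $L^2|_S$. By (b) it extends to $X$, where all sections of $L^2$ are even. This is a contradiction.
\end{proof}

By Lemmas \ref{nodal} and \ref{last}, $G$ is Cartier outside a set of codimension at least four in $\Theta$. Local complete intersections of dimension at least four are parafactorial \cite[XI.3.13]{sga}. Hence $G$ is Cartier, and Theorem \ref{cartier} is proven.

\section{The second quadrisecant}

Jacobians lie in $\Pg$. By Theorem \ref{cartier}, it is thus enough to prove Theorems \ref{main} and \ref{nonsimple} under the following assumptions, which we make from now on: {\it $X$ is not a Jacobian, it has no small subvarieties, and all symmetric Weil divisors on $\Theta$ are Cartier.} In particular $X$ is indecomposable.

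\medskip
\noindent{\bf Divisors of low degree.}
A line bundle on $X$ defines a symmetric endomorphism of $X$. We call its $g$ eigenvalues on $T$ the eigenvalues of the bundle. They are the roots of a monic integer polynomial, and they are real. The following is a norm argument of Kronecker's type.

\begin{lem}\label{eig}
Suppose $M$ and $L^3\otimes M^{-1}$ both have non-zero sections on $\Theta$. Then either $M$ is numerically equivalent to $L^k$ with $0\le k\le3$, or its eigenvalues are $(3\pm\sqrt5)/2$ and $h^0(\Theta,M)=1$.
\end{lem}
\begin{proof}
We have $H^0(X,M)\ne0$ or $H^1(X,M\otimes L^{-1})\ne0$. By the index theorem, either all eigenvalues $\lambda_i$ are non-negative, or at most one is less than $1$. Moreover $\lambda_i+\lambda_j\ge0$ for $i\ne j$. To see this, integrate $\prod_{k\ne i,j}\sqrt{-1}\,dz_k\wedge d\bar z_k$ over the divisor of the section, in diagonalizing coordinates. The same statements hold for the numbers $3-\lambda_i$.

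Suppose $\lambda_1<0$, so that all other eigenvalues are at least $1$. The conjugates of $\lambda_1$ are simple eigenvalues, and their eigenvectors span an abelian subvariety. So there are at least six of them. There are two cases.
\begin{itemize}
\item All $\lambda_i\le3$. Then $\lambda_1\ge-3$. The norm of $(\lambda_1-1)(\lambda_1-2)^2(\lambda_1-3)$ has absolute value at most $600/4^5<1$.
\item Some $\lambda_2>3$. Then $\lambda_3,\dots,\lambda_g\in[1,2]$, $\lambda_1\ge-2$ and $\lambda_2\le5$. The norm of $(\lambda_1-1)(\lambda_1-2)$ has absolute value at most $12^2/4^4<1$.
\end{itemize}
Both are impossible for a non-zero algebraic integer. By symmetry, all $\lambda_i$ lie in $[0,3]$.

Let $\lambda$ be the endomorphism and $y=\lambda^2-3\lambda+1$. The eigenvalues of $y$ lie in $[-\frac54,1]$, so those of $y^3-y$ have absolute value less than $1$. Hence $y^3=y$. There are no proper subvarieties of exponent $1$ or $2$, so $y$ is $0$, $1$ or $-1$. If $y=-1$, then $\lambda-1$ is a projector. If $y=1$, then $\lambda/3$ is a projector. In both cases $\lambda$ is a scalar, as there are no small subvarieties. If $y=0$, then $M$ is a principal polarization and $M\otimes L^{-1}$ has index $g/2>1$, so $h^0(\Theta,M)=1$.
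\end{proof}

\begin{lem}\label{coprime}
If $u,v\in X$ are distinct and non-zero, the divisors of $\theta_u$ and $\theta_v$ on $\Theta$ have no common component.
\end{lem}
\begin{proof}
Let $Y_u$ be the divisor of $\theta_u$ on $\Theta$. Suppose $Y_u=W+W'$ with both terms effective and non-zero. The symmetric divisors $W+(-1)^*W$ and $W'+(-1)^*W'$ define line bundles with product $L^2$. By Lemma \ref{eig} both are numerically equivalent to $L$. Thus every such $W$ has half the degree of $Y_u$, so $W$ and $W'$ are prime. Moreover $W$ is not symmetric, since otherwise it would be Cartier and the class of $L$ would be divisible by two.

Now let $W$ be a common component of $Y_u$ and $Y_v$. We have $W\ne Y_u$, since $\theta_v/\theta_u$ is not regular on $\Theta$. So $W$ is not symmetric. The three reflections $z\mapsto-z-u$, $z\mapsto-z-u-v$, $z\mapsto-z-v$ compose to $z\mapsto-z$, so one of them moves $W$. Each of them exchanges two of the divisors $\Theta,\Theta_u,\Theta_v$. After translating and renaming, we may assume that the first one, $\iota$, moves $W$.

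Then $Y_u=W+\iota W$, and $\iota W\subset\Theta_{u-v}$. So $\theta_v\theta_{u-v}/\theta_u$ is regular on $\Theta$, and equals $\p_V\theta$ for some $V\ne0$. Hence on $X$
$$\theta_v\,\theta_{u-v}=\theta_u\,\p_V\theta-\theta\,\p_V\theta_u+{\rm const}\cdot\theta\,\theta_u .$$
By (\ref{add}), $\p_VK(u/2)$ is then a combination of $K(u/2)$ and $K(v-u/2)$, with non-zero second coefficient. For $u$, $v$, $u-v$ non-zero, such a tangent trisecant makes $X$ a Jacobian \cite[Theorem 1.1]{kr}. This is a contradiction.
\end{proof}

In particular, the divisor on $\Theta$ of a product of non-trivial translates of $\theta$ determines the factors.

\medskip
\noindent{\bf A matrix of cubics.}
Assume now that (\ref{quad}) holds, with the $a_i$ as in the main theorem. We let the indices run over $\pm1,\dots,\pm4$, and put $\bar\imath=-i$, $a_{\bar\imath}=-a_i$, $\alpha_{\bar\imath}=\alpha_i$. Multiplying (\ref{quad}) by $K(z+a_i)$ gives a relation on $\Theta$ among the three products $\theta_{a_i+a_j}\theta_{a_i-a_j}$. By Lemma \ref{coprime} no two of them are proportional, so all $\alpha_i$ are non-zero. Fix square roots, and put $x_{ij}=\sqrt{\alpha_i}\sqrt{\alpha_j}\,\theta_{a_i+a_j}|_\Theta$ for $|i|\ne|j|$.

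We call a set $w=\{i,j,k,m\}$ of indices with distinct absolute values a {\it frame}. For every frame we have
\begin{equation}\label{three}
x_{ij}x_{i\bar\jmath}+x_{ik}x_{i\bar k}+x_{im}x_{i\bar m}=0 .
\end{equation}
Consider the even sections of $L^3|_\Theta$
$$\Delta_{ijk}=x_{i\bar\jmath}\,x_{j\bar k}\,x_{k\bar\imath}+x_{\bar\imath j}\,x_{\bar\jmath k}\,x_{\bar ki}.$$
This is the cubic whose vanishing is used in \cite{kr} for Jacobians. It is symmetric in its indices, and does not change when all three are barred.

Multiply (\ref{three}) by $x_{\bar\imath\bar m}/x_{im}$, and add the analogous expressions for $j$ and $k$. Then subtract (\ref{three}) written for the leading index $\bar m$, and clear denominators. The result is
\begin{equation}\label{syz}
x_{ij}x_{km}\,\Delta_{ij\bar m}+x_{jk}x_{im}\,\Delta_{jk\bar m}+x_{ki}x_{jm}\,\Delta_{ki\bar m}=0 .
\end{equation}

Call a frame positive or negative according to the sign of the product of its indices. Let $[w]=\{w,\bar w\}$ be its class. There are four classes of each sign. A triple of indices lies in one negative and one positive frame. This identifies the sixteen cubics with the entries of a $4\times4$ matrix $\Delta=(\Delta_{AB})$, where $A$ is a negative and $B$ a positive class.

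For a frame $w$ define a vector $t^w$, indexed by the classes of the same sign as $w$. Its entry at $[w]$ is zero. For each splitting $w=\{i,j\}\cup\{k,m\}$, its entry at $[i,j,\bar k,\bar m]$ is $x_{ij}x_{km}$. The three cubics in (\ref{syz}) all lie in the row or column $[i,j,k,\bar m]$, and $m$ may be any of the four elements of $w$. So (\ref{syz}) says that
\begin{equation}\label{ker}
\Delta\,t^w=0\ \hbox{ for positive }w,\qquad t^w\Delta=0\ \hbox{ for negative }w.
\end{equation}

\begin{lem}
The matrix $\Delta$ has rank one at a general point of $\Theta$.
\end{lem}
\begin{proof}
Choose $i,j$ with $2(a_i+a_j)\ne0$. The factor $x_{ij}$ of the first term of $\Delta_{i\bar\jmath k}$ does not occur in the second term. So $\Delta\ne0$ by Lemma \ref{coprime}.

Complete $i,j$ to a frame $w=\{i,j,k,m\}$ with $a_i+a_j+a_k+a_m\ne0$; this holds either for $k,m$ or for $\bar k,\bar m$. If $t^w$ and $t^{\bar w}$ were proportional, we would have
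$$x_{ij}\,x_{km}\,x_{\bar\imath\bar k}\,x_{\bar\jmath\bar m}=x_{\bar\imath\bar\jmath}\,x_{\bar k\bar m}\,x_{ik}\,x_{jm}.$$
But the translate $x_{ij}$ does not occur on the right. So $t^w$ and $t^{\bar w}$ are independent, and both vanish at $[w]$. Say $w$ is positive. By (\ref{ker}) the three columns other than $[w]$ span a space of dimension at most one. The relation (\ref{ker}) for a positive frame of another class puts the fourth column in the same space.
\end{proof}

\begin{prop}\label{pair}
Possibly after changing the sign of $a_4$, the following holds for the vectors (\ref{u}). For all choices of $p=\pm u_1$, $q=\pm u_2$, $r=\pm u_3$, $s=\pm u_4$ there are non-zero constants $c_1,c_2,c_3$ with
\begin{equation}\label{plu}
c_1\,\theta_{q+r}\theta_{p+s}+c_2\,\theta_{r+p}\theta_{q+s}+c_3\,\theta_{p+q}\theta_{r+s}=0\qquad\hbox{on }\Theta .
\end{equation}
\end{prop}
\begin{proof}
Write $\Delta_{AB}=f_Ah_B$. We claim that one of the maps $f,h:\Theta\dashrightarrow\mathbb P^3$ is constant. Suppose not. Fix a non-zero entry $\Delta_{AB}$ and put
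$$F=\dv\Delta_{AB}-\min_{A'}\dv\Delta_{A'B},\qquad H=\dv\Delta_{AB}-\min_{B'}\dv\Delta_{AB'},$$
with the minima taken over non-zero entries. These are members of the linear systems defining $f$ and $h$, and $F+H\le\dv\Delta_{AB}$. They are symmetric, since the cubics are even, and so they are Cartier.

Both divisors move, so by Lemma \ref{eig} they are numerically positive multiples of $L$. Their sum is at most $3L$, so one of them is numerically equivalent to $L$. Changing the sign of $a_4$ transposes $\Delta$, so we may assume it is $H$. As $H$ moves, $\cO(H)=L|_\Theta$. We can thus take $h_B=\p_{V_B}\theta$, with the vectors $V_B$ not all proportional.

Any two positive classes can be written as $B=[i,\bar\jmath,k,\bar m]$ and $B'=[i,\bar\jmath,\bar k,m]$. Put $u=a_i+a_j$, and let $Y$ be the scheme $\Theta\cap\Theta_u$. On $Y$, the relations $t^w\cdot h=0$ for $w=\{i,j,k,m\}$ and $w=\{i,j,\bar k,\bar m\}$ read
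$$x_{ik}x_{jm}\,h_B+x_{im}x_{jk}\,h_{B'}=0,\qquad x_{i\bar m}x_{j\bar k}\,h_B+x_{i\bar k}x_{j\bar m}\,h_{B'}=0 .$$
The reflection $z\mapsto-z-u$ preserves $Y$. It turns the coefficients of the second relation into those of the first, and it turns $\p_V\theta$ into $-\p_V\theta_u$. The coefficients are not zero divisors on $Y$, by Lemma \ref{coprime}. Hence
$$\p_{V_B}\theta\ \p_{V_{B'}}\theta_u-\p_{V_{B'}}\theta\ \p_{V_B}\theta_u=0\qquad\hbox{on }Y.$$
The connecting maps for $\Theta$ and for $\Theta_u$ send $\p_V\theta$ and $\p_V\theta_u$ to the same element $V$ of $T\cong H^1(\cO_X)$. So the map $H^0(Y,L\otimes L_u)\to H^2(\cO_X)=\Lambda^2T$ given by the Koszul complex sends the left hand side to $\pm2V_B\wedge V_{B'}$. Thus all $V_B$ are proportional. This contradiction proves the claim.

Changing the sign of $a_4$ if necessary, we may now assume that $f$ is a constant vector. For every negative frame, $t^w\cdot f=0$ is then a linear relation among the three products $x_{ij}x_{km}$. No two of these are proportional, so all $f_A$ are non-zero. These relations are (\ref{plu}) for an odd number of minus signs. For an even number of minus signs, (\ref{plu}) is (\ref{three}).
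\end{proof}

\section{A sheaf of rank two and its sections}

Let $\tau=\{p,q,r\}$ be a triple taken from three different pairs $\pm u_i$. The points $p\pm q$, $q\pm r$, $r\pm p$ are among the $\pm a_i\pm a_j$, so they are non-zero. We define a sheaf on $\Theta$ by
$$E_\tau=\ker\Big((\theta_{q+r},\theta_{r+p},\theta_{p+q}):\ (L_p\oplus L_q\oplus L_r)|_\Theta\longrightarrow(L\otimes L_{p+q+r})|_\Theta\Big).$$
By Lemma \ref{coprime}, outside a set of codimension two in $\Theta$ it is a vector bundle of rank two with determinant $L$. It is modeled on the bundle of pencils over the theta divisor in Mumford's description of Prym varieties \cite{mum}.

\begin{lem}
All the sheaves $E_\tau$ are isomorphic.
\end{lem}
\begin{proof}
The projection to $L_p\oplus L_q$ identifies $E_{\{p,q,r\}}$ with the sheaf of pairs $(y,y')$ such that $\theta_{q+r}y+\theta_{r+p}y'=0$ on $\Theta\cap\Theta_{p+q}$. Let $s$ be either member of the fourth pair. By (\ref{plu}) and Lemma \ref{coprime}, the condition is equivalent to $c_2\theta_{q+s}y-c_1\theta_{p+s}y'=0$. So $E_{\{p,q,r\}}\cong E_{\{p,q,s\}}$. Any two triples are connected by such exchanges.
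\end{proof}

We denote this sheaf by $E$. The next proposition takes the place of the construction of wave solutions in \cite{kr,gk}.

\begin{prop}\label{curve}
The set of $x\in X$ with $H^0(E\otimes P_x)\ne0$ contains a curve.
\end{prop}
\begin{proof}
Let $\mathbf P$ be the Poincar\'e bundle on $X\times X$. For a sheaf $N$ of finite length, $\widehat N=p_{1*}(\mathbf P\otimes p_2^*N)$ is a translation invariant vector bundle, and $H^i(P_t\otimes\widehat N)={\rm Ext}^i(\bbC_{-t},N)$ \cite{muk}. For $x\in X$ let $N_n$ be the dual of $\cO_x/\mathfrak m_x^n$. For a coherent sheaf $\mathcal F$ put
$$\ell_x(\mathcal F)=\lim_{n\to\infty}h^0(X,\mathcal F\otimes\widehat N_n)\le\infty .$$
This number does not change when $\mathcal F$ is translated. The union of the $N_n$ is the injective hull of $\bbC_x$. Therefore $\varinjlim H^1(P_t\otimes\widehat N_n)=0$, and $\ell_x(P_t)$ is $1$ for $t=-x$ and $0$ otherwise.

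Consider on $X$ the sheaf
$$\cN_\tau=\ker\Big((\theta,\theta_{q+r},\theta_{r+p},\theta_{p+q}):\ L_{p+q+r}\oplus L_p\oplus L_q\oplus L_r\longrightarrow L\otimes L_{p+q+r}\Big).$$
Restricting the last three components to $\Theta$ gives an exact sequence
$$0\to P_p\oplus P_q\oplus P_r\to\cN_\tau\to E\to0 .$$
Hence $\ell_x(\cN_\tau)=\ell_x(E)+\#\{t\in\tau:\ t=-x\hbox{ in }X\}$.

The substitution $z\mapsto z-p-q$ transforms $\cN_{\{p,q,r\}}$ into $\cN_{\{-p,-q,r\}}$. Not all $a_i\pm a_j$ are of order two, so we can choose $p$ with $2p\ne0$. Comparing the two sheaves at $x=-p$ gives $\ell_{-p}(E)+1=\ell_{-p}(E)$. Thus $\ell_{-p}(E)=\infty$.

By the theory of cohomology and base change, there is a coherent sheaf $\mathcal Q$ on $X$ with ${\rm Hom}(\mathcal Q,N)=H^0(E\otimes\widehat N)$ for all $N$. Its support is the set in the statement, and $\ell_x(E)$ is the length of $\mathcal Q_x$. So the support has positive dimension at $-p$.
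\end{proof}

We record two properties of the sections. First, fix $\tau$ and let $x\notin\pm\tau$. A non-zero section of $E\otimes P_x$ has the form $(b_1\theta_{p+x},b_2\theta_{q+x},b_3\theta_{r+x})$, and all the constants $b_i$ are non-zero by Lemma \ref{coprime}. It is thus unique up to a factor, and does not vanish along a divisor. The section $(0,\theta_{p+q},-\theta_{p+r})$ of $E\otimes P_p$ does not vanish along a divisor either.

Second, for sections $v$ of $E\otimes P_x$ and $v'$ of $E\otimes P_y$ we have $v\wedge v'\in H^0(\Theta,L_{x+y})$. Suppose $v$ does not vanish along a divisor, $v'\ne0$, and $v\wedge v'=0$. Then $v'/v$ is a non-zero section of $P_{y-x}|_\Theta$, so $x=y$.

\section{The spectral curve}

We now identify $X$ with a Prym variety. The first step follows the ideas of Gunning \cite{gun} and Welters \cite{wel}. Let $C$ be an irreducible curve given by Proposition \ref{curve}, and $\f:\G\to C\subset X$ its normalization. The sections of $E\otimes P_{\f(\xi)}$ form a line bundle $\cL^{-1}$ on $\G$. This gives a family $v_\xi$ of non-zero sections with values in $\cL$. We can write
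\begin{equation}\label{kappa}
v_\xi\wedge v_\eta=\kappa(\xi,\eta)\,\theta(z+\f(\xi)+\f(\eta)),\qquad z\in\Theta .
\end{equation}
Here $\kappa$ is an antisymmetric meromorphic section of $(\cL\boxtimes\cL)\otimes(\f+\f)^*L^{-1}$ on $\G\times\G$.

Let $\mu:J(\G)\to X$ be the homomorphism induced by $\f$. Its adjoint with respect to the principal polarizations is $\mu'(x)=\f^*P_x^{-1}$.

\begin{lem}
We have $C=-C$. If $\s$ is the induced involution of $\G$, then $\mu'\mu=1-\s$ and $\mu\mu'=2$. The divisor of $\kappa$ is the diagonal minus the graph of $\s$.
\end{lem}
\begin{proof}
Where $\f(\xi)+\f(\eta)\ne0$, the section $\kappa$ is regular and vanishes exactly when $v_\xi\wedge v_\eta=0$. By the end of section 4, the only curve along which this happens is the diagonal. For general $z$ the map $\xi\mapsto[v_\xi(z)]\in\mathbb P^1$ is not constant, so the zero is simple.

The set $\f(\xi)+\f(\eta)=0$ is finite unless $C=-C$. In that case its only curve is the graph of $\s$. Along the graph, the theta function in (\ref{kappa}) has a simple zero for general $z\in\Theta$, while the left hand side is generically non-zero. So $\kappa$ has a simple pole there. Restricting to $\G\times\{\eta\}$ we get
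\begin{equation}\label{abel}
\cL\otimes\f^*L_{\f(\eta)}^{-1}\cong\cO(\eta-\s\eta),
\end{equation}
where the term $\s\eta$ is to be omitted if $C\ne-C$.

If $C\ne-C$, this gives $\mu'\mu=1$. Then $\mu\mu'$ is a non-zero projector, hence the identity, and $X=J(\G)$. This is excluded. So $C=-C$ and $\mu'\mu=1-\s$. As $\mu\s=-\mu$, the endomorphism $\mu\mu'$ is twice a non-zero projector. There are no small subvarieties, so $\mu\mu'=2$.
\end{proof}

Thus $\mu'$ is an isogeny onto the image of $1-\s$. It pulls back the polarization of $J(\G)$ to twice that of $X$, and $\deg\cL=\deg\f^*L=2g$.

Let $2n$ be the number of fixed points of $\s$, and $g_0$ the genus of $\G/\s$. If $n=0$, then $\mu'$ has degree one and $X$ is the Prym variety of $\G$. If $n>0$, then $g=g_0+n-1$, and the polarization induced on the image of $1-\s$ has degree $2^{g_0}$ \cite{mum}. So $\mu'$ has degree $2^{n-1}$. It remains to determine this isogeny.

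\begin{lem}\label{glue}
The map $\f$ is exactly two-to-one on the set of fixed points of $\s$.
\end{lem}
\begin{proof}
By (\ref{abel}), the images of the fixed points are congruent modulo $\ker\mu'$. This settles the case $n=1$, so let $n\ge2$.

For $z\in X$ the bundle $M_z=\cL\otimes\f^*P_z$ has Euler characteristic $n$. It has the meromorphic sections
$$\psi_\eta(\xi)=\kappa(\xi,\eta)\,\theta(z+\f(\xi)+\f(\eta)).$$
If $z\notin\Theta$ and $\eta\ne\s\eta$, then $\psi_\eta$ has exactly one pole, a simple one at $\s\eta$. By the residue theorem, every section of $\omega_\G\otimes M_z^{-1}$ vanishes at all such points. So $H^1(M_z)=0$.

Choose $h\ne0$ in $\ker\mu'$. Since $M_{z+h}\cong M_z$, the vanishing holds outside $\Theta\cap\Theta_h$. There the spaces $H^0(M_z)$ form a vector bundle $\cK$ of rank $n$. On $J(\G)$ the determinant of cohomology has class minus the polarization. Hence $\det\cK$ extends to a line bundle on $X$ numerically equivalent to $L^{-2}$.

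For a fixed point $q$ the section $\kappa(\cdot,q)$ has neither zeros nor poles, so $\psi_q$ is a section of $\cK\otimes L_{\f(q)}$. We make two observations.

(i) {\it Any $k$ of the $\psi_q$ span a space of dimension at least $k/2$ for $z\notin\Theta$.} Indeed, the matrix $(\psi_q(q'))$ is skew-symmetric off the diagonal, and its diagonal entries are non-zero multiples of $\theta(z)$. So its sum with its transpose is invertible.

(ii) {\it If $\psi_{q_1},\dots,\psi_{q_n}$ form a basis for general $z$, then $\det\cK\otimes\bigotimes_iL_{\f(q_i)}\cong L^{n-2}$.} Indeed, their exterior product is a non-zero section of this bundle, which is numerically equivalent to $L^{n-2}$. At a general point of $\Theta$ the $\psi_q$ span a space of dimension at most two, by (\ref{kappa}). So the section vanishes to order at least $n-2$ along $\Theta$, and there is no room for other zeros.

By (i), any $2n-1$ of the $\psi_q$ span $\cK$ generically. So each $\psi_q$ belongs to a basis in which it can be replaced by some other $\psi_{q'}$. By (ii), $\f(q')=\f(q)$. Finally, fixed points with the same image have proportional $\psi_q$, so by (i) there cannot be three of them.
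\end{proof}

Let $\G_0$ be the nodal curve obtained from $\G$ by gluing these $n$ pairs of points. The involution $\s$ descends to $\G_0$, fixes exactly the nodes, and preserves their branches. By \cite[\S\S3, 6]{be}, the identity component $X_0$ of the odd part of ${\rm Pic}^0(\G_0)$ is an abelian variety, isogenous by pull-back to the image of $1-\s$. The polarization induced on it from $J(\G)$ is twice a principal one, and $X_0\in\Pg$.

The map $\f$ factors through $\G_0$, so $\mu'$ factors through an isogeny $X\to X_0$. This isogeny preserves the principal polarizations, and is therefore an isomorphism. Hence $X\in\Pg$. Since $\mu'\mu=1-\s$, the curve $C$ is a translate of the Abel--Prym curve.

It remains to show that each $u=u_i$ lies on $C$. Let $v$ be the section of $E\otimes P_u$ from section 4, and suppose $u\notin C$. Then $v_\xi\wedge v=\kappa_u(\xi)\,\theta(z+\f(\xi)+u)$, where $\kappa_u$ has neither zeros nor poles. So $\cL\cong\f^*L_u$, and (\ref{abel}) gives $\mu'(\f(\eta)-u)=\cO(\eta-\s\eta)$ for all $\eta$.
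\begin{itemize}
\item For $n=0$ this is impossible, since $\cO(\eta-\s\eta)$ lies in the non-identity component of the kernel of the norm map \cite{mum}.
\item For $n=1$ the map $\mu'$ is injective, so $u$ is the image of a fixed point.
\item For $n\ge2$, the expression $\kappa_u(\xi)\,\theta(z+\f(\xi)+u)$ is a non-zero section of $\cK\otimes L_u$. It can replace some $\psi_q$ in a basis, and the proof of (ii) applies to the new basis. So again $u=\f(q)$.
\end{itemize}
In all cases we have a contradiction. This completes the proof of Theorems \ref{main} and \ref{nonsimple}.

\end{document}
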